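\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}

\newcommand{\tb}{{\tt tb}}
\newcommand{\tw}{{\tt tw}}
\newcommand{\otb}{\overline{\tt tb}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Maximal contact framings]{Maximal contact framings of knots in tight $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the contact framings of the Legendrian realisations of a knot in a closed tight contact $3$-manifold are bounded above, unless the knot meets a sphere transversely in a single point. No homological assumption is needed, and the bound is explicit and the same for all tight contact structures. As an application we answer a question of Yasui: the unknot is the only knot all of whose $(p,-1)$-cables have maximal Thurston--Bennequin invariant~$-1$.
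\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the question whether a knot in a tight contact $3$-manifold has a largest contact framing. The framing of a Legendrian knot can always be lowered by stabilisation. An upper bound is what allows one to speak of a maximal Thurston--Bennequin invariant, and it guarantees that a Legendrian knot can be destabilised only finitely often.

For nullhomologous knots such a bound is given by the inequality of Bennequin~\cite{benn83} and Eliashberg~\cite{elia93}, and for rationally nullhomologous knots by that of Baker and Etnyre~\cite{baet12}. Both inequalities need a Seifert surface, integral or rational. A knot of infinite order in homology has none, and indeed the knot $S^1\times\{*\}$ in the tight $S^1\times S^2$ has Legendrian realisations with every framing, cf.~\cite{dige10}. Bounds have been found in special situations, such as linear curves in the $3$-torus~\cite{kand97}, torus knots in $S^1\times S^2$~\cite{cdl15}, and knots in connected sums of copies of $S^1\times S^2$ under a restricted class of isotopies~\cite[Section~2]{yasu16}.\footnote{The number $\tb$ in \cite{yasu16} is measured against a framing read off from the diagram, and general isotopies change that framing. We carry the reference framing along with the isotopy.} We know of no earlier bound for general knots, even in a Stein fillable manifold.

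Here we settle the question for all knots in all closed $3$-manifolds. If a knot meets some sphere transversely in one point, all framings occur. For every other knot, the contact framing in any tight contact structure is smaller than $(2m+5)!$, where $m$ is the number of crossings in a Heegaard diagram of the framed knot (Theorem~\ref{thm:main}). The number is surely far from optimal, and we make no claim about rotation numbers.

The result has consequences in $S^3$ as well. Write $\otb$ for the maximal Thurston--Bennequin invariant and $K_{p,-1}$ for the $(p,-1)$-cable of~$K$. Yasui~\cite{yasu16} found, for every $N$, a non-trivial knot with $\otb(K_{p,-1})=-1$ for all $p\leq N$. At the end of that paper he asked whether a knot satisfying this equation for all $p\geq 1$ has to be the unknot. His examples were explained in terms of thick solid tori by McCullough~\cite{mccu23} and by Chakraborty, Etnyre and Min~\cite{cem}, whose general upper bound \cite[Theorem~1.16]{cem} for these cables is~$-1$. We answer Yasui's question in the affirmative: for a non-trivial knot with $\otb(K)=-1$, the number $\otb(K_{p,-1})+2p$ is eventually constant (Theorem~\ref{thm:cables}).

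Our setting resembles that of the classification of Legendrian rational unknots by Geiges and Onaran~\cite{geon15}, which in turn builds on~\cite{etny13}. They ask only that the knot complement be tight, so that knots in tight manifolds and exceptional knots in overtwisted ones are treated together. The knot is replaced by the contact structure on its exterior, whose boundary slope records the framing. They find that for large framings the answer follows one stable pattern, and that all the knots in this pattern are exceptional. We show that this is a general phenomenon. Their exterior is a solid torus, where the classification of Giroux~\cite{giro00} and Honda~\cite{hond00} is available. We drill tunnels until the exterior becomes a handlebody, and study the dividing sets on its meridional discs.

The idea of maximising the twisting of a Legendrian skeleton and then extracting a normal surface from the dividing curves is due to Colin, Giroux and Honda~\cite{cgh09}, and Lemma~\ref{lem:spiral} is a form of their holonomy lemma. They work with fixed boundary conditions, and their surfaces have Euler characteristic zero. In our situation the dividing set on the boundary varies, and it spirals in the direction opposite to that along the tunnels. This gives a surface of positive Euler characteristic.

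The paper is arranged as follows. Section~\ref{section:diagrams} introduces the Heegaard diagrams, and Section~\ref{section:convex} contains what we need about convex surfaces. The main work is done in Section~\ref{section:exterior}. Sections \ref{section:framings} to~\ref{section:cables} contain the bound on framings, a family of examples given by surgery diagrams, and the application to cables. Sign checks and numerical estimates are postponed to Section~\ref{section:compute}.

\section{Heegaard diagrams of knots}
\label{section:diagrams}
Let $K$ be a knot in a closed, connected, oriented $3$-manifold~$M$, with tubular neighbourhood $\nu K$ and exterior~$E$. Let $\mu$ be the meridian and $\lambda$ a chosen longitude, with $\mu\bullet\lambda=1$ on $\partial(\nu K)$. The class $a\mu+b\lambda$ has \emph{slope}~$a/b$. (This is the reciprocal of the convention in \cite{geon15} and~\cite{hond00}.) We say that $K$ has a \emph{dual sphere} if it meets an embedded sphere transversely in a single point or, equivalently, if $\mu$ bounds a disc in~$E$.

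Contact structures are positive and cooriented. If $K$ is Legendrian with contact framing $n\mu+\lambda$, we write $\tw(K)=n$. A standard neighbourhood of $K$ then has convex boundary with two dividing curves of slope~$n$. A Legendrian knot smoothly isotopic to $K$ will be identified with $K$ by pulling back the contact structure along an isotopy. Our statements hold for every choice of this isotopy.

Attach $g-1$ one-handles (\emph{tunnels}) to $\nu K$ so that the resulting handlebody $H$ has as its complement a handlebody~$W$. We may write $H=R\times[-1,1]$, with corners rounded, where the orientable surface $R$ consists of an annulus with core $K$ and framing~$\lambda$, and of $g-1$ bands attached to one of its boundary circles. Set
\[ F=\partial H=\partial W,\qquad \Gamma_0=\partial R\times\{0\}.\]
Let $c_0\subset F$ be a meridian of~$K$, and $c_1,\ldots,c_{g-1}$ the belt circles of the tunnels. These curves are disjoint, and each meets $\Gamma_0$ twice.

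Let $D$ be a union of $g$ disjoint discs that cut $W$ into a ball, with $\partial D$ in general position with respect to $\Gamma_0$ and the~$c_i$. After some finger moves, each $c_i$ meets $\partial D$ and each component of $\partial D$ meets~$\Gamma_0$. We call these data a \emph{diagram} of $(K,\lambda)$, and set
\[ s=|\partial D\cap(c_0\cup\ldots\cup c_{g-1})|,\qquad r=|\partial D\cap\Gamma_0|,\qquad m=r+s.\]
The number $m$ is the \emph{complexity} of the diagram. Note that $g\leq s$.

Choose thin annular neighbourhoods $A_i=S^1\times[0,1]$ of the $c_i$ that meet $\Gamma_0$ and $\partial D$ in disjoint vertical segments. The $s$ vertical segments of $\partial D$ are called \emph{sides}. They cut the annuli into $s$ \emph{rectangles}. For positive integers $n_0,\ldots,n_{g-1}$, let
\[ \Gamma(n_0,n_1,\ldots,n_{g-1})\subset F\]
be obtained from $\Gamma_0$ by replacing the two segments in each $A_i$ by two parallel helices with $n_i$ full turns. As curves on the handles of~$H$, the helices are to be \emph{right-handed} in $A_0$ and \emph{left-handed} in all other~$A_i$. Each side in $A_i$ meets the helices in $2n_i$ points.

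\section{Convex surfaces}
\label{section:convex}
\subsection{Standard facts}
We use the following results from \cite{giro91} and \cite[Sections 3 and~4]{hond00}. Small isotopies through convex surfaces will be made without comment. On the boundary of a $3$-manifold, `left' and `right' are always meant as seen from outside.

\begin{itemize}
\item[(C1)] Let $c$ be a multicurve on a closed convex surface, transverse to the dividing set~$\Gamma$, such that each component of $c$ meets~$\Gamma$. Then $c$ can be made Legendrian. Discs bounded by $c$ on one side of the surface can be made convex, and the endpoints of their dividing arcs alternate with the points of $c\cap\Gamma$.
\item[(C2)] In a tight manifold a convex sphere has a connected dividing set, and a convex disc has no closed dividing curve.
\item[(C3)] If one cuts along a disc as in (C1) and rounds the edges, a dividing curve arriving at an edge turns right and continues along the next dividing curve of the other face.
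\item[(C4)] If a disc as in (C1) has at least two dividing arcs, and one of them cuts off a single point $p$ of $c\cap\Gamma$, there is a bypass along the arc of $c$ through $p$ that joins the two neighbours of~$p$.
\item[(C5)] Suppose a torus has two linear dividing curves of slope $k\in\Z$, $|k|\geq 2$, and a bypass is attached along an arc of a linear curve of slope~$0$, on the side away from the solid torus with meridian~$\mu$. The new torus has two dividing curves. Their slope is $k+1$ if $k<0$, and $\infty$ if $k>0$.
\item[(C6)] A tight solid torus with convex boundary of slope $\rho\in\Q$ contains, for each rational $\rho'\leq\rho$, a boundary-parallel convex torus with two dividing curves of slope~$\rho'$. If $\rho'\in\Z$, this torus bounds a standard neighbourhood of a Legendrian knot.
\item[(C7)] A tight thickened torus with two dividing curves of slope $n\in\Z$ on its inner boundary and two of slope $\infty$ on its outer boundary contains a basic slice with these slopes, adjacent to the inner boundary. There are two such basic slices.
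\end{itemize}

\subsection{Bypasses in a ball}
The absence of bypasses along an arc forces the dividing curve of a ball to be a spiral.

\begin{lem}
\label{lem:spiral}
Let $B$ be a tight ball with convex boundary and dividing curve~$\Gamma_B$. Let $I\subset\partial B$ be an oriented embedded arc that crosses $\Gamma_B$ transversely in the points $p_1,\ldots,p_N$, in this order. Suppose there is no bypass in $B$ along any of the subarcs $[p_i,p_{i+2}]$. Then, for $i\leq N-2$, the arc of $\Gamma_B$ that leaves $I$ to the left at $p_i$ next meets $I$ at $p_{i+2}$, and it arrives there from the right.
\end{lem}

Since the orientation of $I$ may be reversed, this says that someone who travels along $\Gamma_B$ and crosses $I$ will next cross it in the same direction, two points further to the right, provided there are two such points.

\begin{proof}
The subarc $[p_i,p_{i+1}]$ is a chord in one of the two discs bounded by~$\Gamma_B$. Let $\Lambda_i$ be the arc of $\Gamma_B$ between $p_i$ and $p_{i+1}$ that lies to the left of this chord. We claim that $p_{i+2}\in\Lambda_i$.

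Suppose not. Then $\Gamma_B$ consists of $\Lambda_i$, an arc from $p_{i+1}$ to $p_{i+2}$ on the right of the chord $[p_{i+1},p_{i+2}]$, and a third arc from $p_{i+2}$ to~$p_i$. Pick a point $q$ on the third arc, and extend $[p_i,p_{i+2}]$ by chords from $p_{i+2}$ to $q$ and from $q$ to $p_i$ to a simple closed curve~$c$. To the left of~$c$, the curve $\Gamma_B$ joins $p_i$ to $p_{i+1}$ and $p_{i+2}$ to~$q$.

Span $c$ by a convex disc in~$B$. Its two dividing arcs cut off either $p_i$ and $p_{i+2}$, or $p_{i+1}$ and~$q$. Consider the ball bounded by this disc and the part of $\partial B$ to the left of~$c$. By (C3), a dividing curve arriving at $c$ from the left turns against the orientation of~$c$. In the first case, therefore, the boundary of this ball has two dividing curves, contradicting~(C2). In the second case (C4) gives a bypass along $[p_i,p_{i+2}]$. This proves the claim.

It follows that $\Lambda_{i+1}$ is the part of $\Lambda_i$ between $p_{i+1}$ and~$p_{i+2}$. In particular, the arcs $\Lambda_i$ are nested. The rest of $\Lambda_i$ runs from $p_i$ to $p_{i+2}$, where it arrives from the right. It contains no further~$p_j$, because $p_j\in\Lambda_{i+1}$ for $j>i$, and $p_j\notin\Lambda_{j+1}\supset\Lambda_i$ for $j<i$.
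\end{proof}

\section{The knot exterior}
\label{section:exterior}
All our results are consequences of the following statement.

\begin{prop}
\label{prop:exterior}
Let $(K,\lambda)$ have a diagram of complexity~$m$. Suppose $E$ carries a tight contact structure with convex boundary and two dividing curves of integral slope $n\geq(2m+5)!$. Then either $\mu$ bounds a disc in~$E$, or $E$ contains a boundary-parallel convex torus with two dividing curves of slope~$\infty$.
\end{prop}

For the rest of this section we assume that there is no such torus, and we construct the disc.

\subsection{The tunnels}
\begin{lem}
\label{lem:tunnels}
The handlebody $W$ can be isotoped into the interior of $E$ so that $F$ is convex with dividing set $\Gamma=\Gamma(n,n_1,\ldots,n_{g-1})$, $n_i\geq 1$, and so that there is no bypass in $W$ along a subarc of a side, or of a nearby parallel segment.
\end{lem}

\begin{proof}
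Take a convex parallel copy of $\partial E$, isotoped so that its dividing set consists of the two longitudes of the diagram, twisted $n$ times along~$c_0$. The feet of the tunnels then lie on the dividing set. Make the cores of the tunnels Legendrian, leaving the torus in the direction of its contact vector field. Remove from $E$ the collar cut off by the torus, together with thin standard neighbourhoods of these arcs. The boundary of what remains is convex, with two dividing arcs along each tunnel. These differ from the arcs of $\Gamma_0$ by a number of full twists, and each stabilisation of the core adds a left-handed one. So there are positions of $W$ with a dividing set of the stated form. Choose one with $n_1+\cdots+n_{g-1}$ minimal.

Suppose there is a bypass along a vertical arc in~$A_i$. The arc crosses $\Gamma$ three times, so $n_i\geq 2$, where $n_0=n$. Attaching the bypass moves $F$ into $W$ and changes the dividing set only inside~$A_i$. If $i\geq 1$, then (C5), applied to the torus obtained by identifying the two ends of~$A_i$, shows that $n_i$ is replaced by $n_i-1$. This contradicts minimality.

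If $i=0$, each of $c_1,\ldots,c_{g-1}$ still meets the dividing set twice. These curves bound discs in $E$ outside the new handlebody, each with a single dividing arc. Compressing along the discs removes the tunnels. The result is a boundary-parallel convex torus whose dividing set is that of $\partial E$, changed by the bypass. By (C5) it has two dividing curves of slope~$\infty$, contrary to our assumption.
\end{proof}

\subsection{The dividing curve of the ball}
Make $D$ convex with Legendrian boundary and cut $W$ along it. This gives a tight ball~$B$, whose boundary contains two copies $D^{\pm}$ of~$D$. Each side gives rise to two \emph{edges} on $\partial B$, and each of these $2s$ edges separates a rectangle from $D^+$ or~$D^-$.

The dividing curve $\Gamma_B$ is made up of \emph{steps}, which are alternately components of $\Gamma\setminus\partial D$ and dividing arcs of~$D^{\pm}$. Consecutive steps are joined by short \emph{turns} along~$\partial D^{\pm}$. On each side, choose a coordinate in which the points of $\Gamma$ are consecutive integers, and the endpoints of dividing arcs of $D$ between them are half-integers. By (C3), a turn moves half a unit to the right.

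Call a step \emph{regular} if it crosses a rectangle from side to side, or if it lies in $D^{\pm}$ and both its ends are among these half-integer points. In the second case the two ends lie on different sides, since otherwise an innermost arc would, by (C4), contradict Lemma~\ref{lem:tunnels}. The \emph{type} of a regular step consists of the rectangle or disc containing it and the two edges it joins. The steps of one type form a parallel family with consecutive endpoints.

A step is \emph{good} if it is regular and there are at least two steps of the same type on either side of it. A \emph{run} is a maximal sequence of consecutive good steps, and a run is \emph{long} if it has at least $6s$ steps.

\begin{lem}
\label{lem:runs}
{\rm (a)} The sequence of types in a long run is periodic. A period crosses each edge at most once, and each step lies two units to the right of the step one period earlier.

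{\rm (b)} Call the cyclic sequence of types in a period, up to reversal, a \emph{loop}. The different loops can be represented by disjoint simple closed curves on~$\partial B$, transverse to the edges and composed of arcs of the corresponding types.
\end{lem}

\begin{proof}
(a) Number the steps of the run as $e_1,e_2,\ldots$. Choose $i<j$ with $j-i$ minimal such that $e_i$ and $e_j$ start on the same edge. Then $j-i\leq 2s$, and $e_i,\ldots,e_{j-1}$ start on distinct edges. By Lemma~\ref{lem:tunnels} we can apply Lemma~\ref{lem:spiral} to a copy of the edge pushed slightly into the adjacent rectangle. Since $e_i$ is good, there are two further points to its right. So $e_j$ starts two units to the right of~$e_i$, in the same direction.

Again because $e_i$ is good, $e_j$ has the same type as $e_i$ and ends two units to its right. Hence $e_{j+1}$ starts two units to the right of~$e_{i+1}$. This argument can be repeated forwards and backwards to the ends of the run.

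(b) A long run contains at least three periods. For each loop choose one period that is preceded and followed by a full period of the same run, and join its two ends by a segment in the edge that contains them. This gives a simple closed curve.

If two of these curves meet, they have turns on a common edge at distance at most~$2$. Follow $\Gamma_B$ from both turns in the same direction. The first path consists of good steps for a whole period, so the second path stays parallel to it until both return to that edge. Thus the two loops coincide. Curves belonging to different loops are therefore disjoint, and a small perturbation makes them transverse to the edges.
\end{proof}

Cut each long run into consecutive periods and a remainder shorter than a period. For each loop $\alpha$, let $x_\alpha$ be the total number of these periods that represent~$\alpha$. In Section~\ref{subsection:count} we check that
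\begin{equation}
\label{eqn:C}
\text{at most $C:=144m^2$ steps lie outside these periods.}
\end{equation}

\subsection{Surfaces and their Euler characteristic}
Each type $e$ of regular arc in $D$ gives two types $e^{\pm}$ of steps in~$D^{\pm}$. Write $[e\in\alpha]$ for the number of times, $0$ or~$1$, that a type $e$ occurs in the loop~$\alpha$. Define a matrix $\mathbf{A}$, with one row for each type $e$ in $D$ and one column for each loop, by
\[ \mathbf{A}_{e\alpha}=[e^+\in\alpha]-[e^-\in\alpha].\]

Let $y=(y_\alpha)$ be a vector of non-negative integers with $\mathbf{A}y=0$. Take $y_\alpha$ parallel copies of the curve representing $\alpha$ in Lemma~\ref{lem:runs}(b), and span all these curves by disjoint discs in~$B$. The curves have equally many arcs of each type in $D^+$ and in~$D^-$. A system of disjoint arcs in $D$ is determined by these numbers, up to an isotopy preserving the sides. So the discs can be glued along $D$ to a properly embedded surface $S_y\subset W$.

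The boundary of $S_y$ consists of arcs crossing rectangles. Each boundary curve therefore runs monotonically round some~$A_i$. Being embedded, it crosses every rectangle of $A_i$ once and is parallel to~$c_i$.

\begin{lem}
\label{lem:Euler}
If a component $S$ of $S_y$ has $k_i$ boundary curves in~$A_i$, then
\[ \chi(S)=k_0-(k_1+\cdots+k_{g-1}).\]
\end{lem}

\begin{proof}
When a directed path crosses an edge or a side, define its \emph{height} there to be the coordinate or its negative, whichever increases towards the right of the path. For a directed regular step, let $t$ be the final height minus the initial height. Parallel steps have the same value of~$t$. Reversing the direction exchanges the two ends and changes the sign of both heights, so it does not affect~$t$. Thus we have a number $t(e)$ for each type~$e$. It has three properties.

First, left and right are interchanged on the two copies of~$D$, so
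\begin{equation}
\label{eqn:cancel}
t(e^+)+t(e^-)=0.
\end{equation}

Secondly, let $\alpha$ be a loop with $d(\alpha)$ steps in~$D^{\pm}$. A period contains $2d(\alpha)$ turns, each of which raises the height by~$1/2$. By Lemma~\ref{lem:runs}(a) the total rise is~$2$. Hence
\begin{equation}
\label{eqn:period}
\sum_{e\in\alpha}t(e)=2-d(\alpha).
\end{equation}

Thirdly, the sum of the $t(e)$ over the rectangles of $A_i$ is the rise of a helix in one turn round the annulus. As we verify in Section~\ref{subsection:signs},
\begin{equation}
\label{eqn:helix}
\sum_{e\subset A_i}t(e)=\begin{cases}
+2 & \text{for $i=0$,}\\
-2 & \text{for $i\geq 1$.}
\end{cases}
\end{equation}

Suppose $S$ consists of $f$ discs glued along $a$ arcs in~$D$, so that $\chi(S)=f-a$. Sum (\ref{eqn:period}) over these discs. On the right we get $2f-2a$. On the left, the contributions of $D^+$ and $D^-$ cancel by~(\ref{eqn:cancel}). What remains is a sum over the arcs of~$\partial S$, which equals $2k_0-2(k_1+\cdots+k_{g-1})$ by~(\ref{eqn:helix}).
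\end{proof}

\subsection{Proof of Proposition~\ref{prop:exterior}}
Let $e_0$ be the type of the steps crossing one fixed rectangle of~$A_0$, and set
\[ \ell(y)=\sum_\alpha[e_0\in\alpha]\,y_\alpha.\]
There are at least $2n-2$ steps of type~$e_0$, since each of the two helices can leave $A_0$ only once in a given direction. There are exactly as many steps of type $e^+$ as of type~$e^-$. So by (\ref{eqn:C}) the vector $x=(x_\alpha)$ satisfies
\begin{equation}
\label{eqn:approx}
x\geq 0,\qquad |(\mathbf{A}x)_e|\leq C\;\;\text{for all $e$},\qquad \ell(x)\geq 2n-2-C.
\end{equation}
In Section~\ref{subsection:linear} we deduce from this and from $n\geq(2m+5)!$ that there is an integral vector $y\geq 0$ with $\mathbf{A}y=0$ and $\ell(y)>0$.

Some component $S$ of $S_y$ then has $k_0\geq 1$. Cap off its boundary curves in $A_1,\ldots,A_{g-1}$ with disjoint cocore discs of the tunnels, and extend those in $A_0$ through the collar to~$\partial E$. We obtain a connected, properly embedded surface in $E$ whose boundary consists of $k_0$ meridians. By Lemma~\ref{lem:Euler} its Euler characteristic is $k_0>0$. Hence it is a disc.\qed

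\section{Tight and exceptional knots}
\label{section:framings}
We can now state the main result. Part (c) describes what happens above the bound if we ask only that the complement of the knot be tight.

\begin{thm}
\label{thm:main}
Let $K$ be a knot in a closed, connected, oriented $3$-manifold~$M$, and let $m$ be the complexity of a diagram of $(K,\lambda)$.

{\rm (a)} If $K$ has a dual sphere, then in every contact structure on $M$ it has Legendrian realisations with any prescribed value of~$\tw$.

{\rm (b)} If $K$ has no dual sphere, then every Legendrian realisation $L$ of~$K$, in every tight contact structure on~$M$, satisfies
\[ \tw(L)<(2m+5)!.\]

{\rm (c)} Suppose $K$ has no dual sphere, and $L$ is a Legendrian realisation with tight complement and $\tw(L)=n\geq(2m+5)!$. Then the ambient contact structure is overtwisted. The exterior of $L$ is obtained from a tight contact structure on $E$ with two meridional dividing curves by attaching one of the two basic slices with slopes $n$ and~$\infty$.
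\end{thm}

\begin{proof}
Part (a) is the light bulb trick. Choose a collar $S^2\times[0,1]$ of the dual sphere that meets $K$ in $\{\text{north pole}\}\times[0,1]$. Rotate $S^2\times\{u\}$ about the polar axis through the angle $4\pi u$. This diffeomorphism preserves $K$ and changes its framings by~$2$. It is isotopic to the identity, since $\pi_1(\mathrm{SO}(3))=\Z_2$. Its powers, together with stabilisations, produce all framings.

In the situation of (c), we apply Proposition~\ref{prop:exterior} to the complement of a standard neighbourhood of~$L$. Since $\mu$ does not bound a disc in~$E$, we find a boundary-parallel convex torus with two meridional dividing curves. The description of the exterior follows from~(C7). A Legendrian divide on this torus bounds a meridional disc of~$K$, and its contact framing agrees with the framing given by that disc. It is thus an unknot with $\tb=0$, so the contact structure on $M$ is overtwisted. This proves (c), and (b) is an immediate consequence.
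\end{proof}

In particular, a Legendrian knot without a dual sphere in a closed tight manifold is always obtained by stabilisations, possibly none, from one that does not destabilise.

Part (c) extends the stable pattern of~\cite{geon15}. For the rational unknot in $L(p,1)$, the exterior is a solid torus that carries $p$ tight contact structures with two dividing curves parallel to~$\mu$. So (c) leaves room for $2p$ exceptional knots of each large framing, up to coarse equivalence. This is the number realised by the surgery diagrams in~\cite{geon15}. For the existence of exceptional realisations of other knots, with arbitrary framing, see~\cite{cemm}.

\section{Knots dual to surfaces of bounded genus}
\label{section:examples}
A knot of infinite order may meet a closed surface in a single point. By analogy with the Bennequin inequality, one might expect the genus of such a surface to control the framing. The following examples, a dual form of the construction in~\cite{yasu16}, indicate otherwise.

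Write the square knot $P_0$ as a band sum of the two-component unlink, in such a way that $j$ left-handed full twists in the band give a pretzel knot $P_j$ of type $(3,-3,\pm 2j)$. This has determinant~$9$, so it is non-trivial. Let $J$ be a small circle round the band. Since $P_0$ has a Seifert surface disjoint from~$J$, the genera of the $P_j$ are bounded.

Let $M_j$ be the result of $0$-surgery along~$P_j$, and $K_j\subset M_j$ the core of the surgery, framed by the meridian of~$P_j$. Then $K_j$ has infinite order and meets a closed surface of bounded genus once. It has no dual sphere, because $P_j$ is non-trivial. So its contact framings in tight structures are bounded for each~$j$.

\begin{prop}
Given $n\in\Z$, for all sufficiently large $j$ the knot $K_j$ has a Legendrian realisation with $\tw=n$ in a Stein fillable contact structure on~$M_j$.
\end{prop}

\begin{proof}
Let $Z$ be a meridian of~$J$. A slam dunk and a Rolfsen twist show that surgery along $P_0,J,Z$ with coefficients $0,0,-j$ gives~$M_j$. These moves do not alter the framings of~$P_0$, whose linking number with $J$ is zero.

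Omit $Z$ for the moment. By sliding over $J$ one can pass the band through any strand, so $P_0$ is an unknot in the $0$-surgery along~$J$. The remaining diagram therefore describes $S^1\times S^2\,\#\,S^1\times S^2$, and the core of the surgery along $P_0$ has a dual sphere. Equip this manifold with the Stein fillable structure given by contact $(+1)$-surgeries along two unlinked standard Legendrian unknots~\cite{dgs04}.

By Theorem~\ref{thm:main}(a) we may take the core to be Legendrian with $\tw=n$. Approximate $Z$ by a Legendrian knot in its complement. For large $j$, this can be stabilised to have contact framing $-j+1$. Contact $(-1)$-surgery along it gives a Stein fillable structure on~$M_j$, cf.~\cite{gomp98}.
\end{proof}

\section{Cables in the $3$-sphere}
\label{section:cables}
Now let $K$ be a knot in the standard contact $S^3$, with $\lambda$ the Seifert longitude. The cable $K_{p,-1}$ is the curve of class $p\lambda-\mu$ on $\partial(\nu K)$. Thus $K_{1,-1}=K$, and all these cables of the unknot are unknots.

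\begin{thm}
\label{thm:cables}
{\rm (a)} For every non-trivial knot $K$ with $\otb(K)=-1$ there is an integer $k\geq 1$ such that
\[ \otb(K_{p,-1})=k-2p\quad\text{for all $p>k$.}\]

{\rm (b)} A knot $K$ is the unknot if and only if $\otb(K_{p,-1})=-1$ for all $p\geq 1$.
\end{thm}

\begin{proof}
Part (b) follows from~(a). For (a), we consider solid tori $N\subset S^3$ with convex boundary and core isotopic to~$K$. Their slopes are finite by tightness, and negative by (C6), since $\otb(K)=-1$. The slope $-1$ occurs.

We claim that the slope $-1/n$ occurs for only finitely many $n\geq 1$. By (C6) we may assume that $\partial N$ has two dividing curves. Regard the exterior $E$ of $N$ as the exterior of the core $K^*$ of $0$-surgery along~$K$, with meridian $\mu^*=\lambda$ and longitude $\lambda^*=-\mu$. Then $\mu^*\bullet\lambda^*=1$, and the dividing curves lie in the class
\[ n\lambda-\mu=n\mu^*+\lambda^*.\]
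For large $n$, Proposition~\ref{prop:exterior} applies to $(K^*,\lambda^*)$. The curve $\mu^*=\lambda$ does not bound a disc in~$E$, since $K$ is non-trivial. So $N$ is contained in a solid torus whose dividing curves are parallel to~$\lambda$, that is, of slope~$0$. This is impossible, and the claim follows.

Let $k$ be the largest integer for which the slope $-1/k$ occurs. By (C6), every slope that occurs has the form $-a/b$ with $a,b$ coprime positive integers and $b\leq a(k+1)-1$.

The rest of the argument is as in~\cite{etho05}. Let $p>k$, and let $L$ be a Legendrian realisation of $K_{p,-1}$. Then $\tb(L)=-p+\tau$, where $\tau$ is the twisting of the contact planes relative to the cabling torus. If $\tau\leq 0$, this torus can be made convex relative to~$L$, and $-2\tau$ is the number of points in which $L$ meets the dividing set. With $-a/b$ the slope of the torus, we get
\[ -\tau\geq ap-b\geq a(p-k-1)+1\geq p-k>0.\]
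This also rules out $\tau>0$, since we could then stabilise $L$ to have $\tau=0$. Hence $\tb(L)\leq k-2p$. Equality holds for a ruling curve of slope $-1/p$ on a torus with two dividing curves of slope~$-1/k$.
\end{proof}

By Yasui's examples, the integer $k$ can be arbitrarily large.

\section{Deferred computations}
\label{section:compute}
\subsection{Signs}
\label{subsection:signs}
Lemma~\ref{lem:Euler} depends on the comparison between the direction of the turns and that of the helices. Both can be read off from the positive contact form $\cos z\,dx-\sin z\,dy$ on~$\R^3$.

The $z$-axis is Legendrian, and the contact planes twist left-handedly along it. With respect to the contact vector field $x\partial_x+y\partial_y$, the dividing set of the cylinder $x^2+y^2=1$ is
\[ \theta+z\in\pi/2+\pi\Z,\]
where $\theta$ is the polar angle. This is a pair of left-handed helices.

Round the edge of the region $\{x\leq 1,\,y\leq 1\}$ with the quarter $0\leq\theta\leq\pi/2$ of this cylinder. In passing from the face $x=1$ to the face $y=1$, a dividing curve descends by~$\pi/2$. Seen from outside, with the $z$-axis pointing upwards, this passage is from left to right, so the descent is a right turn. This confirms~(C3).

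In a full turn round the cylinder a helix descends by~$2\pi$. Seen from outside the cylinder, it has moved two strands to the right. The annuli $A_i$ are viewed from outside~$W$, that is, from inside the handles of~$H$, and this reverses the sign. So the left-handed helices in $A_1,\ldots,A_{g-1}$ contribute~$-2$, and the right-handed ones in $A_0$ contribute~$+2$. This is~(\ref{eqn:helix}).

\subsection{The number of steps}
\label{subsection:count}
Outside the annuli, $\Gamma$ consists of $2g$ arcs, which $\partial D$ cuts into $2g+r\leq 2m$ pieces. Every irregular step in $F$ contains one of these pieces.

The endpoints of the dividing arcs of $D$ alternate with the points of $\Gamma\cap\partial D$. All but $r+s=m$ of them lie between two points of one side. So there are at most $2m$ irregular steps in~$D^{\pm}$.

In a disc with $h$ sides, disjoint arcs can join at most $2h$ different pairs of sides. Hence there are at most $2s$ types in~$D$, and at most $s+4s\leq 5m$ types of steps in all. At most four steps of each type fail to be good.

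Altogether at most $24m$ steps are not good, and so there are at most $24m$ runs. In each run, long or not, fewer than $6m$ steps lie outside the periods we have counted. The total is at most $24m+24m(6m-1)=144m^2$, as claimed in~(\ref{eqn:C}).

\subsection{The linear estimate}
\label{subsection:linear}
We use an estimate for vertex solutions of the kind familiar from normal surface theory, cf.~\cite{hlp99}. The matrix $\mathbf{A}$ has at most $2m$ rows, and its entries are $0$ or~$\pm 1$. With $x$ as in (\ref{eqn:approx}), consider the non-empty polyhedron
\[ \mathcal{P}=\{ w\geq 0 : \mathbf{A}w=\mathbf{A}x\}.\]

Suppose that $\ell(y)=0$ for all integral $y\geq 0$ with $\mathbf{A}y=0$. The cone $\{y\geq 0:\mathbf{A}y=0\}$ is rational, so $\ell$ vanishes on it. Then $\ell$ attains its maximum on $\mathcal{P}$ at a vertex. A vertex has at most $2m$ non-zero coordinates, and by Cramer's rule each of them is at most $(2m)!\,C$. With (\ref{eqn:approx}) we obtain
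\[ 2n-2-C\leq\ell(x)\leq 2m\,(2m)!\,C.\]
(If there are no loops, then $\ell(x)=0$ and this holds as well.) Hence
\[ n\leq 1+72m^2+144m^3(2m)!<336\,m^3(2m)!\leq(2m+5)!,\]
contrary to the assumption on~$n$.

\end{document}
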